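\documentclass[draftclsnofoot,onecolumn,letterpaper]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mH}{\mathsf{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Uniform Quantum Decoupling in Relative Entropy and the Classical Capacity of Almost All Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a relative-entropy decoupling theorem that holds for all input states at once and has no additive error. If a Hilbert--Schmidt coefficient of a channel is at most $1/12$, then its output is no more correlated with any quantum reference than the outcome of one fixed rank-one measurement of the input. A Haar-random channel on $d$-dimensional systems meets this condition with high probability once its environment dimension exceeds a constant multiple of $d$, and this order is optimal. It follows that, for large $d$, all but a fraction $3e^{-2d}$ of the quantum channels, measured by volume, have Holevo information that is exactly additive with that of every other channel. Their classical capacity is therefore single-letter, and it is typically $(1+o(1))/(2d\ln 2)$ bits. We also show that the entanglement cost equals the entanglement of formation on the corresponding random subspaces, and we obtain a single-letter rate for soft covering with entangled codewords.
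\end{abstract}

\section{Introduction}

The decoupling problem asks how much correlation with a reference system survives when the other half of a bipartite state passes through a channel. For a Haar-random unitary followed by a fixed channel, the trace-distance answer is the one-shot theorem of \cite{dupuis}. Decoupling underlies the coding theorem for quantum information \cite{hhwy} and fully quantum soft covering \cite{atif}. He and Pradhan \cite{he} replaced the trace distance by the relative entropy in both decoupling and covering, and their decoupling bound was sharpened in \cite{bcy}. In all these results the state is fixed before the unitary is drawn, and the conclusion is an additive bound on the error.

As emphasized in \cite{he}, soft covering has a single-letter rate, whereas channel coding in general does not. For classical messages, the capacity of a channel $\mN$ is \cite{holevo,sw}
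\begin{equation}\label{hsw}
C(\mN)=\lim_{n\to\infty}\tfrac1n\chi(\mN^{\otimes n}),
\end{equation}
where $\chi$ is the Holevo information. Hastings \cite{hastings} used random channels to show that the limit cannot always be removed; see also \cite{asw,bcn}. The gap is now known to be unbounded \cite{wang,clw}. On the other hand, $\chi$ is additive for entanglement-breaking \cite{shor}, depolarizing \cite{king} and Hadamard \cite{kmnr} channels, and recent work covers amplitude damping \cite{tang} and all qubit channels \cite{wu}. In high dimension these classes occupy a vanishing fraction of the set of channels. For random channels, the methods of \cite{montanaro,fn} bound regularized output entropies but do not give exact additivity. To our knowledge, it has remained open whether a typical channel needs the limit in \eqref{hsw}.

In this work, we show that in high dimension it does not. The tool is a new form of relative-entropy decoupling. Since a sender chooses the input after seeing the channel, we need a bound that is uniform in the state. Since we want exact additivity, we can allow no additive error. We meet both requirements by comparing the channel with a measurement (Theorem \ref{thm-dec}), and we show that random channels satisfy the hypothesis of this comparison (Theorem \ref{thm-rand}). Additivity with an arbitrary partner follows (Theorem \ref{thm-add}), and it holds for almost all channels (Corollary \ref{cor-flat}).

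Several ingredients come from earlier work. The passage from a comparison with a measurement to additivity is Shor's argument \cite{shor}, developed further in \cite{behy,wy}. The variational formula for relative entropy goes back to Lesniewski and Ruskai \cite{lr}. Zhu and Wang \cite{zw} compared two channels by lifting observables through a non-positive map that obeys a Schwarz inequality, in order to prove that a private capacity vanishes; see also \cite{hirche}. Our lift is the classical-shadow estimator of \cite{hkp} with operator coefficients. It obeys the Schwarz inequality only up to an excess term. The main new step removes this term by comparing the two channels at \emph{different} points of the segment joining a state to the product of its marginals.

Section \ref{sec-pre} collects definitions and lemmas, and Section \ref{sec-main} states the results. Sections \ref{sec-dec}, \ref{sec-rand} and \ref{sec-app} treat decoupling, random channels and the applications, in that order. The appendices prove the lemmas and compute the typical capacity.

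\section{Preliminaries}\label{sec-pre}

All spaces are finite-dimensional. We write $\mL(\mH)$ for the linear operators on $\mH$, $\mD(\mH)$ for the states, $\pi$ for the maximally mixed state, and $\log=\log_2$. A channel $\mN\colon\mL(\mH_A)\to\mL(\mH_B)$ has a Stinespring isometry $V\colon\mH_A\to\mH_B\otimes\mH_E$, an adjoint $\mN^\dagger$ and a complement $\mN^c$. The dimensions of $A,B,E$ are $a,b,r$. Identity maps on other systems are suppressed. The traceless part of an operator $K$ is $K^\circ$, and $\|\cdot\|_p$ is the Schatten norm. The von Neumann entropy is $H$, and $I(R:B)=D(\rho_{RB}\|\rho_R\otimes\rho_B)$.

\subsection{Useful definitions}

\begin{definition}[Hilbert--Schmidt coefficient]\label{def-kappa}
The number $\kappa(\mN)\in[0,\infty]$ is the least $\kappa$ such that
$$\big\|\mN^\dagger(T)^\circ\big\|_2^2\le\kappa\,\tr[\mN(\rho)T^\dagger T]\qquad\text{for all }T\in\mL(\mH_B),\ \rho\in\mD(\mH_A).$$
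Replacing $T$ by $T^\dagger$ gives the same bound with $TT^\dagger$ on the right.
\end{definition}

\begin{definition}[Design measurement]\label{def-M}
Fix finitely many unit vectors $\varphi_x\in\mH_A$ and probabilities $\mu_x$ with
\begin{equation}\label{design}
\sum_x\mu_x\ket{\varphi_x}\bra{\varphi_x}^{\otimes3}=\frac{1}{a(a+1)(a+2)}\sum_{g\in S_3}W_g,
\end{equation}
where $W_g$ permutes the tensor factors. They exist by Carath\'eodory's theorem, because the right side is the Haar average. Put $M_x=a\mu_x\ket{\varphi_x}\bra{\varphi_x}$ and $\mM(\theta)=\sum_x\tr[M_x\theta]\ket x\bra x_X$.
\end{definition}

\begin{definition}[Holevo information]
The entanglement of formation $E_F(B:E)_\omega$ is the least average of $H(B)$ over pure-state decompositions of $\omega_{BE}$. The Holevo information can be written as \cite{msw}
\begin{equation}\label{msw}
\chi(\mN)=\max_{\rho}\big\{H(\mN(\rho))-E_F(B:E)_{V\rho V^\dagger}\big\}.
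\end{equation}
We call $\mN$ \emph{strongly additive} if $\chi(\mN\otimes\Omega)=\chi(\mN)+\chi(\Omega)$ for every channel $\Omega$.
\end{definition}

\subsection{Useful lemmas}

For $\omega\ge0$ and $s>0$, define the Hilbertian seminorm and the quadratic form
\begin{align*}
\|T\|_{\omega,s}^2&:=\tr[\omega T^\dagger T]+s\tr[\omega TT^\dagger],\\
q_s(\omega,\Delta)&:=\sup_T\big\{2\re\tr[\Delta T]-\|T\|_{\omega,s}^2\big\}.
\end{align*}
Note that $\|T\|_{\omega,s}^2$ is linear and increasing in $\omega$.

\begin{lemma}[Integral formula; cf.\ \cite{lr}]\label{lem-int}
Let $\rho,\sigma$ be states with $\supp\rho\subset\supp\sigma$. Then
$$(\ln2)\,D(\rho\|\sigma)=\int_0^\infty\frac{ds}{1+s}\int_0^1(1-t)\,q_s\big(t\rho+(1-t)\sigma,\ \rho-\sigma\big)\,dt.$$
\end{lemma}

The next lemma realizes any observable on $RA$ through the measurement $\mM$. It is essential that the coefficient of $Z^\dagger Z$ is one.

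\begin{lemma}[Lifting through the measurement]\label{lem-lift}
Write $Z\in\mL(\mH_R\otimes\mH_A)$ as $Z=K+Y\otimes I_A$ with $\tr_AK=0$, and let
$$\hat Z:=\sum_x\big((a+1)\bra{\varphi_x}K\ket{\varphi_x}+Y\big)\otimes\ket x\bra x_X.$$
Then $\mM^\dagger(\hat Z)=Z$. Moreover, for every state $\omega_{RA}$ and every $s>0$,
$$\|\hat Z\|_{\mM(\omega),s}^2\le\|Z\|_{\omega,s}^2+2\|K\|_{\omega_R\otimes I_A,s}^2.$$
\end{lemma}

Both lemmas are proved in Appendix \ref{app-lem}.

\section{Main Results}\label{sec-main}

\subsection{Uniform Quantum Decoupling}

\begin{theorem}[Uniform decoupling]\label{thm-dec}
Suppose $\kappa(\mN)\le\frac1{12}$. For every system $R$ and every state $\rho_{RA}$, the states $\rho_{RB}=\mN(\rho_{RA})$ and $\rho_{RX}=\mM(\rho_{RA})$ satisfy
\begin{equation}\label{main}
D(\rho_{RB}\|\rho_R\otimes\rho_B)\le D(\rho_{RX}\|\rho_R\otimes\rho_X).
\end{equation}
\end{theorem}

\begin{theorem}[Random channels]\label{thm-rand}
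There is a universal constant $c_0$ with the following property. If $r\ge c_0(a+b)^2/b$ and $V$ is a Haar-random isometry, then $\kappa(\mN)\le\frac1{12}$ with probability at least $1-3e^{-(a+b)}$.
\end{theorem}

For $a\le b$ it is thus enough that $r\ge4c_0b$. This order cannot be improved. Applied to pure states, \eqref{main} gives $I(R:B)\le H(R)$, so the coherent information of $\mN$ is never positive. But for $2\le a\le b$ and $r<b$, a random channel almost surely has positive coherent information \cite{sd}.

\subsection{Classical Capacity and Entanglement Cost}

\begin{theorem}[Additivity]\label{thm-add}
Suppose $\kappa(\mN)\le\frac1{12}$.
\begin{enumerate}
\item Every state on $BEB'E'$ whose $BE$ marginal is supported on the range of $V$ satisfies
\begin{equation}\label{ssa}
E_F(BB':EE')\ge E_F(B:E)+E_F(B':E').
\end{equation}
In particular, the entanglement cost of every state supported on the range of $V$ equals its entanglement of formation.
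\item The channel $\mN$ is strongly additive. We have $C(\mN)=\chi(\mN)$, and $C(\mN\otimes\Omega)=\chi(\mN)+C(\Omega)$ for every channel $\Omega$. The minimum output entropy of $\mN$ is also additive with that of every channel. The same statements hold for $\mN^c$.
\end{enumerate}
\end{theorem}

The channels from $A$ to $B$ form a convex body. Its normalized Lebesgue measure is the law of the Haar-random channel with $r=ab$ \cite{knppz}. The inequality $ab\ge c_0(a+b)^2/b$ holds when $a\ge4c_0$ and $b^2\ge4c_0a$. Theorems \ref{thm-rand} and \ref{thm-add} therefore give the following.

\begin{corollary}[Almost all channels]\label{cor-flat}
Let $a\ge4c_0$ and $b^2\ge4c_0a$. Outside a set of relative volume at most $3e^{-(a+b)}$, every channel from $A$ to $B$ is strongly additive and has $C(\mN)=\chi(\mN)$. This applies in particular to $a=b=d$ for all $d\ge4c_0$.
\end{corollary}

With the regularization removed, the typical capacity can be computed. The next statement is proved in Appendix \ref{app-val}; the Lebesgue measure is the case $r=d^2$.

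\begin{proposition}[Typical capacity]\label{prop-val}
Let $a=b=d\to\infty$ and $r/d\to\infty$. For the Haar-random channel, $\frac rd\,C(\mN)\to\frac1{2\ln2}$ in probability.
\end{proposition}

The criterion also has deterministic uses. Let $\mathcal P_\lambda(\theta)=\lambda\theta+(1-\lambda)\tr[\theta]\pi$ be the depolarizing channel on $A$.

\begin{corollary}[Depolarized inputs]\label{cor-dep}
For every channel $\Lambda$ with input $A$ and every $0\le\lambda\le\frac1{4\sqrt a}$, the channel $\Lambda\circ\mathcal P_\lambda$ is strongly additive.
\end{corollary}

\subsection{Soft Covering with Entangled Codewords}

Let $\mathcal E=\{p_x,\rho_x\}$ be a finite ensemble of states on $A^n$, possibly entangled across the $n$ uses. Draw $x_1,\dots,x_\Theta$ independently from $p$, and define the covering error
$$\delta(\mathcal E,\Theta):=\EE\,D\Big(\frac1\Theta\sum_{j=1}^\Theta\mN^{\otimes n}(\rho_{x_j})\,\Big\|\,\sum_xp_x\mN^{\otimes n}(\rho_x)\Big).$$

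\begin{corollary}[Covering rate]\label{cor-cov}
Suppose $\kappa(\mN)\le\frac1{12}$, and let $\Theta=\lceil2^{n\nu}\rceil$ with $\nu\ge0$. As $n\to\infty$, the quantity $\sup_{\mathcal E}\delta(\mathcal E,\Theta)$ vanishes exponentially if $\nu>\chi(\mN)$ and diverges if $\nu<\chi(\mN)$.
\end{corollary}

\subsection{Comparison with Earlier Results}

The decoupling bounds of \cite{he,bcy} concern the average over a unitary for a given state, and the unitary may be followed by any channel. Theorem \ref{thm-dec} requires a small coefficient $\kappa$. In return, one channel serves all states and references. The absence of an error term matters: with an extra $\epsilon$ on the right of \eqref{main}, the argument of Section \ref{sec-app} would give only $C(\mN)\le\chi(\mN)+\epsilon$.

For an entanglement-breaking channel, an inequality of the form \eqref{main} follows from data processing, because the channel factors through a measurement. The channels treated here need not factor in this way. For $a=b=d$, the volume radius of the entanglement-breaking channels is only $O(d^{-1/2})$ times that of all channels \cite{swz}. Their relative volume thus tends to zero, while the relative volume in Corollary \ref{cor-flat} tends to one. Likewise, $\mathcal P_\lambda$ breaks entanglement only for $\lambda\le1/(a+1)$, while Corollary \ref{cor-dep} allows $\lambda$ of order $a^{-1/2}$.

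\section{Uniform Quantum Decoupling}\label{sec-dec}

\begin{proof}[Proof of Theorem \ref{thm-dec}]
Fix $s>0$ and omit it from the seminorms. For $F\in\{A,B,X\}$, put
$$\sigma_{RF}=\rho_R\otimes\rho_F,\qquad\Delta_F=\rho_{RF}-\sigma_{RF},\qquad\omega_F^t=t\rho_{RF}+(1-t)\sigma_{RF},$$
and let $q_F(t)=q_s(\omega_F^t,\Delta_F)\ge0$. We identify $Y\in\mL(\mH_R)$ with $Y\otimes I$. All the states just defined have marginal $\rho_R$. They therefore give $Y$ the same seminorm, denoted $\|Y\|$, and $\tr[\Delta_FY]=0$.

Call $T\in\mL(\mH_R\otimes\mH_F)$ \emph{centered} if $\tr_F[(I\otimes\rho_F)T]=0$. Every operator is a centered operator plus an element of $\mL(\mH_R)$. Because $\sigma_{RF}$ is a product state, a centered $T$ satisfies
\begin{equation}\label{pyth}
\|T+Y\|_{\sigma_{RF}}^2=\|T\|_{\sigma_{RF}}^2+\|Y\|^2\qquad\text{for all }Y\in\mL(\mH_R).
\end{equation}

\emph{Step 1: the quadratic form at the output.}
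Let $T$ be a centered operator on $RB$. Choose $Y_T\in\mL(\mH_R)$ to minimize $\|T-Y_T\|_{\rho_{RB}}$, and set
$$v=\|T-Y_T\|_{\rho_{RB}}^2,\qquad m=\|Y_T\|^2,\qquad w=\|T\|_{\sigma_{RB}}^2.$$
By orthogonality,
\begin{equation}\label{proj}
\|T+Y\|_{\rho_{RB}}^2=v+\|Y+Y_T\|^2\qquad\text{for all }Y\in\mL(\mH_R).
\end{equation}
For $u\in(0,1)$, \eqref{pyth} and \eqref{proj} give
$$\|T+Y\|_{\omega_B^u}^2=uv+(1-u)w+u\|Y+Y_T\|^2+(1-u)\|Y\|^2.$$
The last two terms have minimum $u(1-u)m$, attained at $Y=-uY_T$. Hence
\begin{equation}\label{qB}
q_B(u)=\sup_{T\text{ centered}}\Big\{2\re\tr[\Delta_BT]-\big(uv+u(1-u)m+(1-u)w\big)\Big\}.
\end{equation}

\emph{Step 2: a test for the measurement.}
Keep $T$ as above, let $t\in(0,1)$, and set $Z=\mN^\dagger(T)-tY_T$. Let $K$ and $\hat Z$ be as in Lemma \ref{lem-lift}. Then
\begin{equation}\label{pair}
\tr[\Delta_X\hat Z]=\tr[\Delta_AZ]=\tr[\Delta_BT].
\end{equation}
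Put $h=\|K\|_{\rho_R\otimes I_A}^2$. We need three estimates.

First, diagonalize $\rho_R=\sum_kp_k\ket k\bra k$ and write $T=\sum_{k,l}\ket k\bra l\otimes T_{kl}$. Then $K=\sum_{k,l}\ket k\bra l\otimes\mN^\dagger(T_{kl})^\circ$. Definition \ref{def-kappa}, applied with the input $\rho_A$, yields
\begin{align}
h&=\sum_{k,l}(p_l+sp_k)\big\|\mN^\dagger(T_{kl})^\circ\big\|_2^2\notag\\
&\le\kappa(\mN)\sum_{k,l}\big(p_l\tr[\rho_BT_{kl}^\dagger T_{kl}]+sp_k\tr[\rho_BT_{kl}T_{kl}^\dagger]\big)\le\frac w{12}.\label{est1}
\end{align}
Second, $Z=\mN^\dagger(T-tY_T)$. The Schwarz inequality for the unital completely positive map $\mN^\dagger$, together with \eqref{proj}, gives
\begin{equation}\label{est2}
\|Z\|_{\rho_{RA}}^2\le\|T-tY_T\|_{\rho_{RB}}^2=v+(1-t)^2m.
\end{equation}
Third, $\mN^\dagger(T)$ is centered because $\mN(\rho_A)=\rho_B$, and it differs from $K$ by an element of $\mL(\mH_R)$. Using \eqref{pyth} twice and then $\rho_A\le I_A$,
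\begin{equation}\label{est3}
\|Z\|_{\sigma_{RA}}^2=\|\mN^\dagger(T)\|_{\sigma_{RA}}^2+t^2m\le\|K\|_{\sigma_{RA}}^2+t^2m\le h+t^2m.
\end{equation}
Now apply Lemma \ref{lem-lift} to $\omega_A^t$ and insert \eqref{est1}--\eqref{est3}:
\begin{align}
\|\hat Z\|_{\omega_X^t}^2&\le t\big(v+(1-t)^2m\big)+(1-t)(h+t^2m)+2h\notag\\
&\le tv+t(1-t)m+\tfrac14w.\label{normX}
\end{align}

\emph{Step 3: change of interpolation parameter.}
For $t\in(0,\frac12)$, let
$$u=4t(1-t)\in(0,1),\qquad\beta=\frac1{4(1-u)}.$$
Since $1-u=(1-2t)^2\le1-t$, we have
$$\beta u\ge t,\qquad\beta u(1-u)=t(1-t),\qquad\beta(1-u)=\tfrac14.$$
Thus \eqref{normX} is at most $\beta\big(uv+u(1-u)m+(1-u)w\big)$. Use $\hat Z/\beta$ as a test in the definition of $q_X(t)$, and take the supremum over centered $T$. By \eqref{pair} and \eqref{qB},
$$q_X(t)\ge\frac{q_B(u)}\beta=4(1-u)\,q_B(u).$$
The map $t\mapsto u$ is a bijection from $(0,\frac12)$ onto $(0,1)$ with $du=4(1-2t)\,dt$. Therefore
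$$\int_0^1(1-t)q_X(t)\,dt\ge\int_0^{1/2}(1-2t)\,4(1-u)q_B(u)\,dt=\int_0^1(1-u)q_B(u)\,du.$$
This holds for every $s>0$. Integrating against $ds/(1+s)$ and applying Lemma \ref{lem-int} to both sides proves \eqref{main}.
\end{proof}

\section{Random Channels}\label{sec-rand}

\begin{proof}[Proof of Theorem \ref{thm-rand}]
Let $G_1,\dots,G_r$ be independent $b\times a$ matrices with i.i.d.\ standard complex Gaussian entries. Put $S=(\sum_jG_j^\dagger G_j)^{-1/2}$. The isometry $V=\sum_jG_jS\otimes\ket j_E$ is Haar-distributed, and
$$\mN^\dagger(T)=S\Phi(T)S,\qquad\Phi(T):=\sum_jG_j^\dagger TG_j,\qquad\EE\,\Phi(T)=r\tr[T]I_A.$$

\emph{Step 1: a lower bound on the outputs.}
For unit vectors $\xi\in\mH_B$ and $\psi\in\mH_A$, let $f(\xi,\psi)=\sum_j|\bra\xi G_j\ket\psi|^2-r$. For fixed vectors this is a centered sum of $r$ independent unit exponential variables. Chernoff's bound gives $\Pr[|f|>r/8]\le2e^{-r/140}$.

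Choose $\frac14$-nets of the two unit spheres, of sizes at most $9^{2b}$ and $9^{2a}$. In each argument $f$ is a Hermitian form. Hence $\sup|f|$ is at most $4$ times the maximum over the nets \cite[Ch.~4]{vershynin}. Since $r\ge c_0(a+b)$, for large $c_0$ we obtain
\begin{equation}\label{event1}
\frac r2\le\sum_j|\bra\xi G_j\ket\psi|^2\le\frac{3r}2\qquad\text{for all unit }\xi,\psi,
\end{equation}
except with probability $2\cdot81^{a+b}e^{-r/140}\le2e^{-(a+b)}$. Summing over an orthonormal basis of vectors $\xi$ gives $\frac2{3br}I\le S^2\le\frac2{br}I$. Applying \eqref{event1} to the vector $S\psi$ then gives
\begin{equation}\label{lower}
\mN(\rho)\ge\frac{I_B}{3b}\qquad\text{for all }\rho\in\mD(\mH_A).
\end{equation}

\emph{Step 2: the norm of $\Phi-\EE\Phi$.}
We use a moment comparison from \cite{pisier}. The Hilbert--Schmidt operator norm of $\Phi-\EE\Phi$ equals $\|\Xi\|_\infty$, where
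$$\Xi=\sum_j\big(G_j\otimes\bar G_j-\EE[G_j\otimes\bar G_j]\big).$$
Let $p=a+b$. By Jensen's inequality, replacing the expectation inside $\Xi$ by an independent copy $G_j'\otimes\bar G_j'$ can only increase $\EE\|\Xi\|_{2p}^{2p}$. Write $G_j=(P_j+Q_j)/\sqrt2$ and $G_j'=(P_j-Q_j)/\sqrt2$, where $P_j,Q_j$ are again independent standard Gaussian matrices. The difference becomes $\sum_j(P_j\otimes\bar Q_j+Q_j\otimes\bar P_j)$. Hence
$$\EE\|\Xi\|_{2p}^{2p}\le2^{2p}\,\EE\Big\|\sum_jP_j\otimes\bar Q_j\Big\|_{2p}^{2p}=2^{2p}\sum_{\mathbf j}|m_{\mathbf j}|^2,$$
where $m_{\mathbf j}=\EE\tr[G_{j_1}^\dagger G_{j_2}\cdots G_{j_{2p-1}}^\dagger G_{j_{2p}}]$ for $\mathbf j\in\{1,\dots,r\}^{2p}$.

Wick's formula gives $m_{\mathbf j}\ge0$. H\"older's inequality gives $m_{\mathbf j}\le m_*:=\EE\|G_1\|_{2p}^{2p}$. Moreover, $\sum_{\mathbf j}m_{\mathbf j}=\EE\|\sum_jG_j\|_{2p}^{2p}=r^pm_*$. Consequently
$$\big(\EE\|\Xi\|_{2p}^{2p}\big)^{1/2p}\le2\sqrt r\,m_*^{1/p}.$$
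The standard tail bound for $\|G_1\|_\infty$ \cite[Ch.~4]{vershynin} gives $(\EE\|G_1\|_\infty^{2p})^{1/2p}=O(\sqrt{a+b+p})$. Since $m_*\le a\,\EE\|G_1\|_\infty^{2p}$ and $a^{1/p}\le2$, we get $m_*^{1/p}=O(a+b)$. By Markov's inequality, there is a universal $c_1$ such that
\begin{equation}\label{event2}
\|\Xi\|_\infty\le c_1\sqrt r\,(a+b)
\end{equation}
except with probability $e^{-(a+b)}$.

\emph{Step 3: the coefficient.}
Assume \eqref{event1} and \eqref{event2}. Since $\EE\Phi$ annihilates traceless operators,
\begin{equation}\label{twotwo}
\|\mN^\dagger(T^\circ)\|_2\le\|S\|_\infty^2\|\Xi\|_\infty\|T^\circ\|_2\le\frac{2c_1(a+b)}{b\sqrt r}\|T\|_2.
\end{equation}
As $\mN^\dagger$ is unital, $\mN^\dagger(T)^\circ=\mN^\dagger(T^\circ)^\circ$, and passing to the traceless part does not increase the $2$-norm. By \eqref{lower}, $\|T\|_2^2\le3b\tr[\mN(\rho)T^\dagger T]$. It follows that
$$\kappa(\mN)\le\frac{12c_1^2(a+b)^2}{br},$$
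which is at most $\frac1{12}$ when $c_0\ge144c_1^2$.
\end{proof}

\section{Additivity and Soft Covering}\label{sec-app}

\begin{proof}[Proof of Theorem \ref{thm-add}]
Consider first a pure state on $BEB'E'$ with the stated support. It is the image under $V$ of a pure state on $AB'E'$. Theorem \ref{thm-dec} with $R=B'$ gives
$$H(BB')=H(B)+H(B')-I(B':B)\ge H(B)+H(B'|X).$$
Concavity of the entropy gives $H(B)\ge E_F(B:E)$. Each $M_x$ has rank one, so the state of $B'E'$ conditioned on $x$ is pure. These conditional states average to the $B'E'$ marginal, and thus $H(B'|X)\ge E_F(B':E')$. This proves \eqref{ssa} for pure states.

For a mixed state, every member of an optimal decomposition has the required support. Averaging and the convexity of $E_F$ give \eqref{ssa}. Iterating it yields $E_F(\omega^{\otimes n})=nE_F(\omega)$ for states $\omega$ on the range of $V$. The entanglement cost is the regularization of $E_F$ \cite{hht}, so the first part follows.

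For the second part, let $\Omega$ have output $B'$ and environment $E'$. For any joint input, \eqref{ssa} and subadditivity give
$$H(BB')-E_F(BB':EE')\le\big[H(B)-E_F(B:E)\big]+\big[H(B')-E_F(B':E')\big].$$
By \eqref{msw}, $\chi(\mN\otimes\Omega)\le\chi(\mN)+\chi(\Omega)$, and product ensembles attain equality. Iteration gives $\chi(\mN^{\otimes n}\otimes\Omega^{\otimes n})=n\chi(\mN)+\chi(\Omega^{\otimes n})$. The capacity formulas now follow from \eqref{hsw}. The minimum output entropy equals $\min_\rho E_F(B:E)_{V\rho V^\dagger}$, so its additivity also follows from \eqref{ssa}. Finally, \eqref{ssa} is symmetric between outputs and environments, so the same arguments apply to $\mN^c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dep}]
Let $\mN=\Lambda\circ\mathcal P_\lambda$. Then $\mN^\dagger(T)^\circ=\lambda\Lambda^\dagger(T)^\circ$ and $\mN(\rho)\ge(1-\lambda)\Lambda(\pi)$. By the Schwarz inequality,
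$$\|\mN^\dagger(T)^\circ\|_2^2\le\lambda^2\tr[\Lambda^\dagger(T^\dagger T)]=a\lambda^2\tr[\Lambda(\pi)T^\dagger T]\le\frac{a\lambda^2}{1-\lambda}\tr[\mN(\rho)T^\dagger T].$$
Hence $\kappa(\mN)\le\frac1{16}\cdot\frac43=\frac1{12}$, and Theorem \ref{thm-add} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-cov}]
Let $\sigma$ denote the codebook average in the definition of $\delta$, and let $\bar\sigma=\EE\sigma$. Then $\delta(\mathcal E,\Theta)=H(\bar\sigma)-\EE H(\sigma)$.

Let $\chi_\alpha$ be the Holevo information defined with the sandwiched R\'enyi divergence $\tilde D_\alpha$, that is, the supremum over ensembles of $\inf_\tau\tilde D_\alpha(\rho_{XB}\|\rho_X\otimes\tau_B)$. We use two known results. By \cite{cg}, for $\alpha\in(1,2)$,
$$\epsilon:=\tfrac12\EE\|\sigma-\bar\sigma\|_1\le2^{\frac{\alpha-1}\alpha(\chi_\alpha(\mN^{\otimes n})-\log\Theta)}.$$
By \cite{ct}, $\sup_n\frac1n\chi_\alpha(\mN^{\otimes n})\to C(\mN)$ as $\alpha\downarrow1$.

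Theorem \ref{thm-add} gives $C(\mN)=\chi(\mN)$. So for $\nu>\chi(\mN)$, the error $\epsilon$ is exponentially small, uniformly in $\mathcal E$. The Fannes--Audenaert inequality and the concavity of the binary entropy $h_2$ give $\delta\le\epsilon n\log b+h_2(\epsilon)$, which is also exponentially small.

Conversely, $H(\sigma)\le\log\Theta+\frac1\Theta\sum_jH(\mN^{\otimes n}(\rho_{x_j}))$. For the $n$-fold product of an optimal ensemble, this gives $\delta\ge n\chi(\mN)-\log\Theta$.
\end{proof}

\section{Conclusion}

A small Hilbert--Schmidt coefficient forces a channel to decouple every input at least as well as a fixed measurement does. This comparison yields exact additivity, and it applies to almost all channels with large, comparable input and output dimensions. For random channels with $a=b=d$, the environment threshold of order $d$ is optimal for the comparison itself. We have not determined the threshold for additivity, which may be lower. Nor does Corollary \ref{cor-flat} cover small dimensions or inputs of dimension much larger than $b^2$.

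\appendices

\section{Proofs of the Lemmas}\label{app-lem}

\begin{proof}[Proof of Lemma \ref{lem-int}]
Let $\Delta=\rho-\sigma$ and $\omega_t=\sigma+t\Delta$. For $t<1$ the support of $\omega_t$ is that of $\sigma$. In an eigenbasis of $\omega_t$, with eigenvalues $\lambda_i$, we have $\|T\|_{\omega_t,s}^2=\sum_{i,j}(\lambda_j+s\lambda_i)|T_{ij}|^2$. Optimizing each entry gives
$$q_s(\omega_t,\Delta)=\sum_{i,j}\frac{|\Delta_{ij}|^2}{\lambda_j+s\lambda_i},$$
where the sum runs over the support. The function $F(t)=(\ln2)D(\omega_t\|\sigma)$ is continuous on $[0,1]$ and has $F(0)=F'(0)=0$. For $t<1$,
$$F''(t)=\sum_{i,j}|\Delta_{ij}|^2\frac{\ln\lambda_i-\ln\lambda_j}{\lambda_i-\lambda_j}=\int_0^\infty q_s(\omega_t,\Delta)\frac{ds}{1+s},$$
with the quotient read as $1/\lambda_i$ when $\lambda_i=\lambda_j$. Taylor's formula $F(1)=\int_0^1(1-t)F''(t)\,dt$ and Tonelli's theorem finish the proof.
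\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-lift}]
For traceless $P,Q\in\mL(\mH_A)$, \eqref{design} and its partial traces give
\begin{align*}
(a+1)\sum_x\bra{\varphi_x}P\ket{\varphi_x}M_x&=P,\\
(a+1)^2\sum_x\bra{\varphi_x}P\ket{\varphi_x}\bra{\varphi_x}Q\ket{\varphi_x}M_x&=\frac{a+1}{a+2}\big(PQ+QP+\tr[PQ]I\big).
\end{align*}
Write $K=\sum_iY_i\otimes P_i$ with each $P_i$ traceless. The first identity gives $\mM^\dagger(\hat K)=K$, and hence $\mM^\dagger(\hat Z)=Z$. The second gives
$$\mM^\dagger(\hat K^\dagger\hat K)=\frac{a+1}{a+2}\Big(K^\dagger K+\sum_{i,j}Y_i^\dagger Y_j\otimes P_jP_i^\dagger+\tr_A[K^\dagger K]\otimes I_A\Big).$$
Let $\Gamma$ be the partial transpose on $A$. The middle term equals $N^\Gamma$, where $N=(K^\Gamma)^\dagger K^\Gamma\ge0$ and $\tr_AN=\tr_A[K^\dagger K]$. The map $\theta\mapsto\tr[\theta]I-\theta^{\mathsf T}$ is completely positive, with Kraus operators $\ket i\bra j-\ket j\bra i$ for $i<j$. Therefore $N^\Gamma\le\tr_A[K^\dagger K]\otimes I_A$, and
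$$\mM^\dagger(\hat K^\dagger\hat K)\le K^\dagger K+2\tr_A[K^\dagger K]\otimes I_A.$$
Now $\hat Z=\hat K+Y\otimes I_X$, and $\mM^\dagger$ commutes with multiplication by operators on $R$. The terms of $\mM^\dagger(\hat Z^\dagger\hat Z)$ that contain $Y$ thus equal the corresponding terms of $Z^\dagger Z$. Hence
$$\mM^\dagger(\hat Z^\dagger\hat Z)\le Z^\dagger Z+2\tr_A[K^\dagger K]\otimes I_A.$$
The lift of $Z^\dagger$ is $\hat Z^\dagger$, so the same inequality holds with the order of each product reversed. Take expectations in $\omega$ and add the two inequalities with weights $1$ and $s$.
\end{proof}

\section{Proof of Proposition \ref{prop-val}}\label{app-val}

\begin{proof}
By Theorems \ref{thm-rand} and \ref{thm-add}, it suffices to estimate $\chi(\mN)$. The concentration argument follows \cite{asw}. Fix $\eta\in(0,\frac18]$ and let $L(\theta)=\mN(\theta)-\tr[\theta]\pi$. Below, $c$ denotes positive universal constants, and $d$ is large.

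Repeat Step 1 of Section \ref{sec-rand} with deviation $\eta r/4$ in place of $r/8$. Except with probability $e^{-c\eta^2r}$, all outputs satisfy
\begin{equation}\label{near}
\frac{1-\eta}{1+\eta}\,\pi\le\mN(\rho)\le\frac{1+\eta}{1-\eta}\,\pi.
\end{equation}
Expanding the entropy in the eigenvalues then gives
\begin{equation}\label{taylor}
D(\mN(\rho)\|\pi)=(1+O(\eta))\frac d{2\ln2}\|L(\rho)\|_2^2.
\end{equation}

For a fixed unit vector $\psi$, the vector $z=V\psi$ is uniform on the sphere. View it as a $d\times r$ matrix and put $g(z)=\|zz^\dagger-\pi\|_2$. The mean purity formula \cite{lubkin} gives
$$\EE g^2=\frac{d+r}{dr+1}-\frac1d=\frac{1+o(1)}r.$$
On the set $\mathcal S=\{z:\|z\|_\infty^2\le2/d\}$, the function $g$ has Lipschitz constant at most $2\sqrt{2/d}$. Extend it from $\mathcal S$ to a function $\tilde g$ on the sphere with values in $[0,1]$ and the same constant. By \eqref{near} with $\eta=\frac18$, the complement of $\mathcal S$ has measure at most $e^{-cr}$.

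L\'evy's lemma gives $\Pr[|\tilde g-\EE\tilde g|>y]\le2e^{-cd^2ry^2}$. Thus the variance of $\tilde g$ is $O(1/(d^2r))$, so $\EE\tilde g=(1+o(1))/\sqrt r$, and
$$\Pr\big[|\sqrt r\,\tilde g-1|>\eta\big]\le2e^{-c\eta^2d^2}.$$
Take a union bound over an $\eta$-net of at most $(3/\eta)^{2d}$ unit vectors $\psi$. On the event \eqref{near}, every $V\psi$ lies in $\mathcal S$. So, with probability tending to one, $|\sqrt r\|L(\psi)\|_2-1|\le\eta$ throughout the net, where $\psi$ also denotes the pure state. Every pure state $\psi$ is within $2\eta$ in trace norm of a net point $\psi'$. By linearity, $\|L(\psi)-L(\psi')\|_2\le2\eta\sup_\phi\|L(\phi)\|_2$, the supremum being over pure states. Hence $\sqrt r\|L(\psi)\|_2=1+O(\eta)$ for all pure states.

Next, $\tr[TL(\pi)]=\frac1d\tr[\mN^\dagger(T^\circ)]$, so \eqref{twotwo} gives $\|L(\pi)\|_2=O(1/\sqrt{dr})$. A pure-state ensemble $\{p_x,\psi_x\}$ with average $\bar\rho$ has Holevo information
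$$\sum_xp_xD(\mN(\psi_x)\|\pi)-D(\mN(\bar\rho)\|\pi).$$
By \eqref{taylor}, the first term is $(1+O(\eta))\frac d{2r\ln2}$ for every such ensemble. The subtracted term is nonnegative, and it is $O(1/r)$ for the uniform ensemble on an orthonormal basis. Since $\eta$ is arbitrary, the claim follows.
\end{proof}

\end{document}
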